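\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathop{\mathbf{E}}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bu}{\boldsymbol{u}}
\newcommand{\bg}{\boldsymbol{g}}
\newcommand{\bG}{\boldsymbol{G}}
\newcommand{\bA}{\boldsymbol{A}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\newcommand{\beps}{\boldsymbol{\varepsilon}}
\newcommand{\balpha}{\boldsymbol{\alpha}}
\newcommand{\bdelta}{\boldsymbol{\delta}}
\newcommand{\bell}{\boldsymbol{\ell}}

\title{Finite Subsets of $L_p$ Do Not Obey Lewis's Bound in $L_q$:\\
From Low-Rank Inequalities to Small Witnesses}
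\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the distortion needed to embed finite subsets of $L_p$ into $L_q$, for $1\le p<q\le 2$. By a theorem of Lewis, every $k$-dimensional subspace embeds with distortion $k^{1/p-1/q}$. The usual analogy between $n$ points and $\log n$ dimensions predicts distortion $(\log n)^{1/p-1/q}$ for $n$-point subsets, and for $p>1$ this agrees with the best known lower bound, which comes from Enflo's cube. We show that the prediction is false for all $1<p<q<2$. The proof is a discretization theorem, valid in all normed spaces, which turns a rank-$m$ inequality about $N$ vectors into a metric space with $\exp(m\cdot \mathrm{polylog}(Nm))$ points. Writing $q'=q/(q-1)$, we obtain the following.
\begin{itemize}
\item Some $n$-point subsets of $L_p$ need distortion $(\log n)^{(q'/2)(1/p-1/q)-o(1)}$ in $L_q$. The exponent is larger than the predicted one whenever $q<2$, and the bound also holds for average distortion.
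\item For $q<2$, a subset of $\ell_p^N$ of subexponential size, $\exp(\tilde O(N^{2/q'}))$, is as hard to embed into $L_q$ as all of $\ell_p^N$, up to a universal constant. For $p=1$, the exponent $2/q'$ is optimal.
\end{itemize}
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}

Lewis's theorem \cite{Lew78} controls the geometry of a subspace of $L_p$ in terms of its dimension. One consequence is that, for any $1\le p<q\le 2$ and any $k$-dimensional subspace $E\subset L_p$, there is a linear map $T\colon E\to L_q$ such that all $x\in E$ satisfy
\begin{equation}\label{eq:lewis}
\|x\|_p\le \|Tx\|_q\le k^{1/p-1/q}\cdot\|x\|_p .
\end{equation}
The bound is attained by $E=\ell_p^k$. Statements of this kind have long guided the study of finite metric spaces, where a set of $n$ points tends to behave like a normed space of dimension $\log n$ \cite{JL84,Bou85,Nao18}. For example, the case $p=1$, $q=2$ of (\ref{eq:lewis}) suggests that $n$-point subsets of $L_1$ embed into Hilbert space with distortion $O(\sqrt{\log n})$. This is true \cite{ALN08,CNR24}, and its proof is tied to the best approximation algorithms for Sparsest Cut.

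This paper tests the analogy for the other values of $p$ and $q$. When $q=2$, the question is the nonlinear Lewis problem (see \cite{NR25}). We consider the targets that lie strictly between $L_p$ and Hilbert space.
\begin{quote}
\textbf{Main Question}: For $1<p<q<2$, does every $n$-point subset of $L_p$ embed into $L_q$ with distortion $(\log n)^{1/p-1/q+o(1)}$?
\end{quote}

\subsection{Our Contribution}

A metric space $(X,d)$ embeds into a normed space $Y$ with \emph{distortion} $D$ if some $f\colon X\to Y$ satisfies $d(x,x')/D\le\|f(x)-f(x')\|\le d(x,x')$ for all $x,x'\in X$. We write $c_q(X)$ for the infimum of such $D$ when $Y=L_q$.

Two earlier lower bounds are relevant. The argument of Enflo \cite{Enf69} shows that the cube $\{0,1\}^k\subset\ell_p^k$ needs distortion $k^{1/p-1/q}$, so the bound in the Main Question cannot be improved. At the endpoint $p=1$, Lee and Naor \cite{LN04} showed that diamond graphs need distortion $\Omega(\sqrt{(q-1)\log n})$, so the analogy fails there. Their example is special to $L_1$. Its natural copy in $L_p$ for $p>1$ is a snowflake of a planar metric, and Lee, Mendel and Naor \cite{LMN05} showed that such snowflakes embed into Hilbert space with constant distortion. To our knowledge, no example worse than the cube was known for any $1<p<q<2$.

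\textbf{Our Results.} We answer the Main Question negatively for every such pair. Throughout, we write
\[
q'=\frac{q}{q-1}\qquad\text{and}\qquad
\theta(p,q)=\frac{q'}{2}\left(\frac1p-\frac1q\right).
\]

\begin{theorem}[Main Result (see Theorem~\ref{thm:witness} and Corollary~\ref{cor:n})]\label{thm:main}
Let $1\le p<q\le 2$.
\begin{itemize}
\item \emph{Distortion:} for every large enough $n$, there is an $n$-point set $X\subset L_p$ with
\[
c_q(X)=\Omega_q\left(\left(\frac{\log n}{(\log\log n)^3}\right)^{\theta(p,q)}\right).
\]
\item \emph{Small witnesses:} for every $N\ge2$ which is a power of two, there is a set $X\subset\ell_p^N$ with
\[
\log|X|=O_q\big(N^{2/q'}\log^3N\big)\qquad\text{and}\qquad c_q(X)\ge \frac{1}{42}\cdot N^{1/p-1/q}.
\]
\end{itemize}
\end{theorem}

The exponent $\theta(p,q)$ connects the two earlier examples. It equals Enflo's exponent at $q=2$, and the exponent $1/2$ of Lee and Naor at $p=1$. In between, the gain can be large: for $p=1.01$ and $q=1.1$, the exponent rises from about $0.081$ to about $0.446$. No exponent can exceed $1/2$ (Theorem~\ref{thm:cnr}), so for fixed $q$ ours becomes tight as $p\to1$.

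\begin{figure}[h]
\centering
\begin{tabular}{|c||c|c|}
\hline
\multicolumn{3}{|c|}{Embeddings into $L_q$, for $1<p<q<2$}\\
\hline
Quantity & New Result & Prior Best\\
\hline
Distortion of $n$ points of $L_p$ & $(\log n)^{(q'/2)(1/p-1/q)-o(1)}$ & $(\log n)^{1/p-1/q}$ \cite{Enf69}\\
Size of a witness for $\ell_p^N$ & $\exp(\tilde O(N^{2/q'}))$ & $\exp(O(N))$ \cite{Enf69}\\
\hline
\end{tabular}
\caption{The first row lists lower bounds on the worst-case distortion. The second lists sizes of subsets of $\ell_p^N$ which need distortion $\Omega(N^{1/p-1/q})$.}
\end{figure}

\textbf{Few Points versus Few Dimensions.} A standard way to obtain a finite witness is to take a net of a subspace. This cannot give Theorem~\ref{thm:main}. By (\ref{eq:lewis}), a set with $c_q(X)=\Omega(N^{1/p-1/q})$ must span $\Omega_{p,q}(N)$ dimensions, and a net of the unit ball of such a span has exponentially many points. Our set is instead a union of $N$ grids, each of dimension $\tilde O(N^{2/q'})$. Each grid on its own obeys Lewis's bound. The extra distortion comes from the way the grids overlap.

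\textbf{Worst-Case versus Average Distortion.} Our lower bound holds even if distances only need to be preserved on average. The set $X$ carries a probability measure $\mu$ such that every $1$-Lipschitz map into $L_q$ shrinks the expected distance between two independent samples from $\mu$ by the stated factor. Diamond graphs behave differently, since planar metrics embed into the line with constant average distortion \cite{Rab08}.

We do not determine the exact exponent when $p>1$. The construction also gives nothing beyond the cube when $q=2$, for a reason explained in Appendix~\ref{sec:linear}.

\subsection{Related Work}

\paragraph{Embedding Finite Subsets of $L_p$.} Arora, Lee and Naor \cite{ALN08} proved that $n$-point subsets of $L_1$ have Euclidean distortion $O(\sqrt{\log n}\log\log n)$, and Chang, Naor and Ren \cite{CNR24} removed the $\log\log n$ factor. Naor and Ren \cite{NR25} study the Euclidean distortion of subsets of $L_p$ for $p>2$. The $L_q$ bound of \cite{LN04} was introduced to give a short proof of the theorem of Brinkman and Charikar \cite{BC05} on dimension reduction in $\ell_1$. Average distortion was introduced by Rabinovich \cite{Rab08}; we use the version with respect to a probability measure, as in \cite{Nao21}.

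\paragraph{Discretization.} Ribe's theorem \cite{Rib76} shows that the local linear geometry of a normed space is determined by its metric. Bourgain's discretization theorem \cite{Bou87} makes this quantitative: the distortion of a finite-dimensional space is witnessed by a fine enough net of its unit ball. For $L_q$ targets, Giladi, Naor and Schechtman \cite{GNS12} showed that a net of inverse-polynomial spacing suffices, which amounts to $\exp(O(N\log N))$ points in dimension $N$. From these works, and from Begun \cite{Beg99}, we take the idea of linearizing a Lipschitz map by averaging it over translations. What we add is a way to average in few directions at a time.

The last step of our argument is a discrete form of Pisier's vector-valued Poincar\'e inequality \cite{Pis86}. The matrix we use is the classical one behind the Euclidean subspaces of dimension about $N^{2/r}$ in $\ell_r^N$, for $r>2$ \cite{BDGJN77,FLM77}.

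\subsection{Organization}

Section~\ref{sec:overview} describes the plan of the proof, and Section~\ref{sec:prelim} collects the tools. Section~\ref{sec:disc} proves the discretization theorem for general normed spaces. Section~\ref{sec:lp} applies it to $L_p$ and $L_q$. Appendix~\ref{sec:linear} compares the result with the linear theory.

\section{Overview of Techniques}\label{sec:overview}

The usual reason that $\ell_p^N$ is far from $L_q$ is Rademacher type. A signed sum of the $N$ basis vectors has norm $N^{1/p}$ in $\ell_p^N$, whereas a randomly signed sum of $N$ unit vectors in $L_q$ has expected norm at most $N^{1/q}$. This comparison uses $N$ independent signs, which is why Enflo's witness has $2^N$ points.

When $q<2$, far fewer signs are enough. We give each coordinate $\omega$ a vector $a_\omega\in\{-1,1\}^m$, and we use the coefficients $\langle a_\omega,\beps\rangle$ for a uniform $\beps\in\{-1,1\}^m$. For a suitable choice of the $a_\omega$ with $m\approx N^{2/q'}$, all vectors $y_\omega$ in the unit ball of $L_q$ satisfy
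\begin{equation}\label{eq:plan}
\Ex\Big\|\sum_\omega\langle a_\omega,\beps\rangle y_\omega\Big\|_q\lesssim\sqrt m\cdot N^{1/q},
\qquad\text{whereas}\qquad
\Ex\Big\|\sum_\omega\langle a_\omega,\beps\rangle e_\omega\Big\|_p\gtrsim\sqrt m\cdot N^{1/p}.
\end{equation}
The vectors $J(u)=\sum_\omega\langle a_\omega,u\rangle e_\omega$ on the right lie in a space of dimension at most $m$. Given a $1$-Lipschitz map $f$ into $L_q$, we would like to argue as follows.
\begin{enumerate}
\item We put a grid of points $J(u)$ in $X$, and we smooth $f$ by averaging over a box in this grid.
\item\label{step:key} We show that, at each point of the grid, the increment of the smoothed map in a direction $J(\delta)$ is close to $\sum_\omega\langle a_\omega,\delta\rangle y_\omega$. The vectors $y_\omega$ should have norm at most $1$, and they should not depend on $\delta$.
\item We join two random grid points by a path whose steps have random signs. By (\ref{eq:plan}), the map shrinks their distance by a factor of about $N^{1/p-1/q}$.
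\end{enumerate}
The difficulty is Step~\ref{step:key}. We could split a step along $J(\delta)$ into $N$ coordinate steps, but these start from points that depend on $\delta$, so the resulting vectors $y_\omega$ would depend on $\delta$ too. Averaging over an $N$-dimensional box would remove the dependence, at the price of exponentially many points.

\subsection{Splitting Along a Tree}

We split the coordinates in half repeatedly. For a node $v$ of a binary tree on the coordinates, let $J_v(u)$ be the part of $J(u)$ supported below $v$. A step along $J_v(\delta)$ is a step along $J_{v0}(\delta)$ followed by a step along $J_{v1}(\delta)$. To hide the first step from the second, we add random offsets from the ranges of $J_{v0}$ and $J_{v1}$, which costs only $2m$ dimensions. We then treat the two children separately. Each branch of the recursion involves $O(m\log N)$ dimensions, and $X$ is the union of one grid per branch.

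\subsection{Keeping the Levels Consistent}

The offsets added below $v$ are much longer than the step along $J_v(\delta)$, so they might change the average increment at $v$. We prevent this by making the boxes shrink quickly with depth. Inside a large box, the average increment over one step nearly equals the average increment over $s$ consecutive steps, divided by $s$. The latter depends only on the two endpoints of a long segment, and the offsets move those endpoints by a negligible fraction of its length. A polynomial ratio between consecutive scales suffices, so this costs only polylogarithmic factors in $\log|X|$.

\section{Preliminaries}\label{sec:prelim}

All normed spaces are real, logarithms are in base two, and random variables are in boldface. The symbol $\lesssim$ hides a universal constant, and $\lesssim_q$ hides a constant depending only on $q$. The vector $\beps$ is always uniform in $\{-1,1\}^m$. For an integer $L\ge1$, let $Q(L)=\{-L,\dots,L\}^m$.

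\begin{definition}[Correlated Averages]\label{def:gamma}
Let $A$ be an $N\times m$ sign matrix with rows $a_\omega\in\{-1,1\}^m$. For a normed space $Y$, let
\[
\Gamma_A(Y)=\sup\Big\{\Ex\Big\|\sum_\omega\langle a_\omega,\beps\rangle y_\omega\Big\|\ :\ y_\omega\in Y,\ \|y_\omega\|\le1\text{ for all }\omega\Big\}.
\]
\end{definition}

We will repeatedly use that a large box barely notices a short translation.

\begin{lemma}\label{lem:shift}
Let $\bxi$ be uniform in $Q(L)$ and let $u\in\Z^m$. Suppose $\varphi$ maps $Q(L)\cup(Q(L)+u)$ to vectors of norm at most $C$ in a normed space. Then
\[
\big\|\Ex\varphi(\bxi+u)-\Ex\varphi(\bxi)\big\|\le \frac{Cm\|u\|_\infty}{L}.
\]
\end{lemma}

\begin{proof}
The total variation distance between $\bxi$ and $\bxi+u$ is at most $\sum_i|u_i|/(2L+1)\le m\|u\|_\infty/(2L)$. The two expectations differ by at most $2C$ times this distance.
\end{proof}

We cite two results. The second is only used to show that our bounds are tight at $p=1$.

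\begin{theorem}[Chevet's Inequality \cite{Che78,Gor85}]\label{thm:chevet}
Let $S\subset\R^m$ and $T\subset\R^N$ be subsets of the Euclidean unit balls. If $\bG\in\R^{N\times m}$, $\bg\in\R^m$ and $\bg'\in\R^N$ have independent standard Gaussian entries, then
\[
\Ex\sup_{s\in S,\,t\in T}\langle \bG s,t\rangle\le\Ex\sup_{s\in S}\langle\bg,s\rangle+\Ex\sup_{t\in T}\langle\bg',t\rangle.
\]
\end{theorem}

\begin{theorem}[\cite{CNR24}]\label{thm:cnr}
Every $n$-point subset of $L_1$ embeds into Hilbert space with distortion $O(\sqrt{\log n})$.
\end{theorem}

For $1\le p\le2$, the space $L_p$ is isometric to a subspace of $L_1$, and $\ell_2$ is isometric to a subspace of $L_q$. Hence Theorem~\ref{thm:cnr} gives $c_q(X)\lesssim\sqrt{\log n}$ for every $n$-point set $X\subset L_p$.

\section{Discretizing a Low-Rank Inequality}\label{sec:disc}

Throughout this section, $h,m\ge1$ are integers and $N=2^h$. We index the rows of an $N\times m$ sign matrix $A$ by the strings $\omega\in\{0,1\}^h$. We prove the following theorem.

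\begin{theorem}[Discretization]\label{thm:disc}
Let $V$ be a normed space, and let $z_\omega\in V$ satisfy $\|z_\omega\|\le1$ for all $\omega\in\{0,1\}^h$. There are a finite set $X\subset V$ with
\[
\log|X|\lesssim m\,h^2\log(Nm),
\]
a probability measure $\mu$ on $X$, and a number $R>0$, such that independent $\bx,\bx'\sim\mu$ satisfy
\begin{equation}\label{eq:far}
\Ex\|\bx-\bx'\|\ge\frac R4\cdot\Ex\Big\|\sum_\omega\langle a_\omega,\beps\rangle z_\omega\Big\|,
\end{equation}
while for every normed space $Y$ and every $1$-Lipschitz map $f\colon X\to Y$,
\begin{equation}\label{eq:near}
\Ex\|f(\bx)-f(\bx')\|\le R\cdot\big(\Gamma_A(Y)+3\big).
\end{equation}
\end{theorem}

We first define $X$ and $\mu$. A \emph{node} is a binary string $v$ of length $|v|\le h$. The root is the empty string $\emptyset$, the leaves are the strings of length $h$, and the children of an internal node $v$ are $v0$ and $v1$. For each node $v$, let $J_v\colon\R^m\to V$ be the linear map
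\[
J_v(u)=\sum_{\omega\text{ has prefix }v}\langle a_\omega,u\rangle z_\omega,
\]
and write $J=J_\emptyset$. With $B=Nm$, we have
\begin{equation}\label{eq:J}
J_v=J_{v0}+J_{v1}\quad\text{for internal }v,\qquad\text{and}\qquad\|J_v(u)\|\le B\|u\|_\infty\quad\text{for all }v.
\end{equation}
Define sets of nodes by $S(\emptyset)=\{\emptyset\}$ and
\[
S(v0)=S(v1)=S(v)\cup\{v0,v1\}.
\]
Thus $S(v)$ consists of the nodes on the path from the root to $v$ and their siblings, and $|S(v)|=2|v|+1$. The scales are
\[
K=8B^2,\qquad L_j=K^{2(h+1-j)}\quad(0\le j\le h),\qquad R=KL_0 .
\]

\begin{definition}[The Point Set]\label{def:X}
Let
\[
X=\bigcup_{\omega\in\{0,1\}^h}\Big\{\sum_{w\in S(\omega)}J_w(u_w)\ :\ u_w\in Q(2R)\text{ for all }w\in S(\omega)\Big\},
\]
and let $\mu$ be the distribution of $J(\bu)$, where $\bu$ is uniform in $\{0,\dots,R-1\}^m$.
\end{definition}

Setting some of the $u_w$ to zero shows that $X$ also contains the corresponding sums over $S(v)$, for every node $v$. In particular, $\mu$ is supported on $X$.

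\subsection{Easy Direction: The Set Is Small and Spread Out}

\begin{lemma}\label{lem:easy}
The set $X$ satisfies $\log|X|\lesssim mh^2\log(Nm)$, and the measure $\mu$ satisfies (\ref{eq:far}).
\end{lemma}

\begin{proof}
We have $|X|\le N(4R+1)^{m(2h+1)}$ and $\log R=(2h+3)\log K\lesssim h\log(Nm)$, which gives the first claim.

Let $\bu,\bu'$ be independent and uniform in $\{0,\dots,R-1\}^m$. The coordinates of $\bu-\bu'$ are independent and symmetric, so $\bu-\bu'$ has the same distribution as $(\beps_i|\bu_i-\bu_i'|)_{i\le m}$ for an independent $\beps$. Moreover, $\Ex|\bu_i-\bu'_i|=(R^2-1)/(3R)\ge R/4$, and this value is the same for all $i$. Jensen's inequality, applied conditionally on $\beps$, gives $\Ex\|J(\bu-\bu')\|\ge(R/4)\Ex\|J(\beps)\|$.
\end{proof}

\subsection{Hard Direction: Every Lipschitz Map Contracts on Average}

For the rest of the section, fix a normed space $Y$ and a $1$-Lipschitz map $f\colon X\to Y$. We first describe the increments of a smoothed version of $f$ at one point. We then add these increments along a path.

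\subsubsection{The Average Increments}

Let the vectors $\bxi_w$, one for each node $w$, be independent, with $\bxi_w$ uniform in $Q(L_{|w|})$. The smoothed map is
\[
\bar f(b)=\Ex f\big(J(b+\bxi_\emptyset)\big),\qquad b\in Q(R).
\]

\begin{definition}[The Increments]\label{def:inc}
Fix a base point $b\in\{0,\dots,R-1\}^m$. For a node $v$ and a step $\delta\in\{-1,0,1\}^m$, let
\[
\bx_v=J(b)+\sum_{w\in S(v)}J_w(\bxi_w)
\qquad\text{and}\qquad
\Delta_v(\delta)=\Ex\big[f(\bx_v+J_v(\delta))-f(\bx_v)\big].
\]
For a leaf $\omega$, let
\[
y_\omega=\Ex\big[f(\bx_\omega+z_\omega)-f(\bx_\omega)\big].
\]
\end{definition}

Here $z_\omega=J_\omega(\eta_\omega)$, where $\eta_\omega=((a_\omega)_1,0,\dots,0)\in\Z^m$. Every point at which we evaluate $f$ below is obtained from some $\bx_v$ by adding, to the vectors $\bxi_w$ with $w\in S(v)$, integer vectors of $\ell_\infty$-norm at most $L_0$. Since $R+2L_0\le2R$, all these points lie in $X$.

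Note that $\Delta_\emptyset(\delta)=\bar f(b+\delta)-\bar f(b)$. Also, $\|y_\omega\|\le1$, and $y_\omega$ depends on $b$ but not on $\delta$.

\begin{lemma}[Internal Nodes]\label{lem:internal}
For every internal node $v$ and every $\delta\in\{-1,0,1\}^m$,
\[
\big\|\Delta_v(\delta)-\Delta_{v0}(\delta)-\Delta_{v1}(\delta)\big\|\le\frac{7Bm}{K}.
\]
\end{lemma}

\begin{proof}
Let $j=|v|$. The two children have the same random point, which we call $\bx^+$:
\[
\bx^+=\bx_{v0}=\bx_{v1}=\bx_v+J_{v0}(\bxi_{v0})+J_{v1}(\bxi_{v1}).
\]
By (\ref{eq:J}), $\|\bx^+-\bx_v\|\le2BL_{j+1}$. We compare both $\Delta_v(\delta)$ and $\Delta_{v0}(\delta)+\Delta_{v1}(\delta)$ with
\[
\Delta^+=\Ex\big[f(\bx^++J_v(\delta))-f(\bx^+)\big].
\]

Let $s=KL_{j+1}=L_j/K$, and let $\bx$ be either $\bx_v$ or $\bx^+$. Telescoping gives
\[
f(\bx+sJ_v(\delta))-f(\bx)=\sum_{t=0}^{s-1}\Big(f\big(\bx+(t+1)J_v(\delta)\big)-f\big(\bx+tJ_v(\delta)\big)\Big).
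\]
Each summand has norm at most $B$. The summand with index $t$ is obtained from the one with index $0$ by replacing $\bxi_v$ with $\bxi_v+t\delta$. We condition on all $\bxi_w$ with $w\ne v$ and apply Lemma~\ref{lem:shift} to each summand. This gives
\begin{equation}\label{eq:long}
\Big\|\frac1s\Ex\big[f(\bx+sJ_v(\delta))-f(\bx)\big]-\Ex\big[f(\bx+J_v(\delta))-f(\bx)\big]\Big\|\le\frac{Bms}{L_j}=\frac{Bm}{K}.
\end{equation}
Since $f$ is $1$-Lipschitz, replacing $\bx_v$ by $\bx^+$ changes the first term in (\ref{eq:long}) by at most $2\cdot2BL_{j+1}/s=4B/K$. Using (\ref{eq:long}) for both choices of $\bx$, we obtain
\begin{equation}\label{eq:inherit}
\|\Delta_v(\delta)-\Delta^+\|\le\frac{2Bm}{K}+\frac{4B}{K}\le\frac{6Bm}{K}.
\end{equation}

Next, since $J_v=J_{v0}+J_{v1}$,
\[
\Delta^+=\Ex\big[f(\bx^++J_{v0}(\delta))-f(\bx^+)\big]
+\Ex\big[f(\bx^++J_{v0}(\delta)+J_{v1}(\delta))-f(\bx^++J_{v0}(\delta))\big].
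\]
The first expectation is $\Delta_{v0}(\delta)$. The second is the expression defining $\Delta_{v1}(\delta)$, with $\bxi_{v0}$ replaced by $\bxi_{v0}+\delta$. By Lemma~\ref{lem:shift}, it is within $Bm/L_{j+1}\le Bm/K$ of $\Delta_{v1}(\delta)$. Together with (\ref{eq:inherit}), this proves the lemma.
\end{proof}

\begin{lemma}[Leaves]\label{lem:leaf}
For every leaf $\omega$ and every $\delta\in\{-1,0,1\}^m$,
\[
\big\|\Delta_\omega(\delta)-\langle a_\omega,\delta\rangle y_\omega\big\|\le\frac{Bm}{K}.
\]
\end{lemma}

\begin{proof}
Let $c=\langle a_\omega,\delta\rangle$. This is an integer with $|c|\le m$, and $J_\omega(\delta)=cz_\omega$. For an integer $t$ with $|t|\le m$, let
\[
d_t=\Ex\big[f(\bx_\omega+(t+1)z_\omega)-f(\bx_\omega+tz_\omega)\big].
\]
Then $\Delta_\omega(\delta)=\sum_{t=0}^{c-1}d_t$ if $c\ge0$, and $\Delta_\omega(\delta)=-\sum_{t=c}^{-1}d_t$ if $c<0$. The vector $d_t$ is obtained from $d_0=y_\omega$ by replacing $\bxi_\omega$ with $\bxi_\omega+t\eta_\omega$. Lemma~\ref{lem:shift}, with $C=1$, gives $\|d_t-y_\omega\|\le m^2/L_h=m^2/K^2$. The total error is therefore at most $m^3/K^2\le Bm/K$.
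\end{proof}

\begin{corollary}\label{cor:local}
For every $b\in\{0,\dots,R-1\}^m$, there are vectors $y_\omega\in Y$ of norm at most $1$ such that, for all $\delta\in\{-1,0,1\}^m$,
\[
\Big\|\bar f(b+\delta)-\bar f(b)-\sum_\omega\langle a_\omega,\delta\rangle y_\omega\Big\|\le1.
\]
\end{corollary}

\begin{proof}
The sum of $\Delta_v(\delta)-\Delta_{v0}(\delta)-\Delta_{v1}(\delta)$ over the $N-1$ internal nodes equals $\Delta_\emptyset(\delta)-\sum_\omega\Delta_\omega(\delta)$. By Lemmas~\ref{lem:internal} and~\ref{lem:leaf}, the total error is at most $8NBm/K=8B^2/K=1$.
\end{proof}

\subsubsection{From Single Steps to Random Pairs}

The vectors $y_\omega$ change with the base point. We therefore need a path between two random points along which the signs of each step are independent of the current position. We obtain one by walking on a discrete torus and folding it onto the box.

\begin{lemma}\label{lem:walk}
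If $\bu,\bu'$ are independent and uniform in $\{0,\dots,R-1\}^m$, then
\[
\Ex\|\bar f(\bu)-\bar f(\bu')\|\le R\cdot\big(\Gamma_A(Y)+2\big).
\]
\end{lemma}

\begin{proof}
Let $\Z_{2R}$ be the integers modulo $2R$. Define $\tau\colon\Z_{2R}\to\{0,\dots,R-1\}$ by $\tau(r)=r$ for $0\le r<R$ and $\tau(r)=2R-1-r$ for $R\le r<2R$. The map $\tau$ is two-to-one, and it changes by at most $1$ between neighbors on the cycle. If $\tau(r)\notin\{0,R-1\}$, then there is a sign $\sigma(r)$ with $\tau(r\pm1)-\tau(r)=\pm\sigma(r)$. We apply $\tau$ to vectors coordinatewise.

Let $\balpha$, $\bell$ and $\beps$ be independent, where $\balpha$ is uniform in $\Z_{2R}^m$. The coordinates $\bell_i\in\{0,\dots,R\}$ are independent, and each is distributed as the distance on the cycle from $0$ to a uniform element of $\Z_{2R}$. Then $(\beps_i\bell_i)_{i\le m}$ is uniform in $\Z_{2R}^m$. For $0\le t\le R$, let
\[
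\balpha^t=\balpha+\big(\beps_i\min\{\bell_i,t\}\big)_{i\le m}\qquad\text{and}\qquad\bu^t=\tau(\balpha^t).
\]
The endpoints $\bu^0$ and $\bu^R$ are independent and uniform in $\{0,\dots,R-1\}^m$. So it suffices to show that each step satisfies $\Ex\|\bar f(\bu^{t+1})-\bar f(\bu^t)\|\le\Gamma_A(Y)+2$.

Fix $t<R$, and let $\bdelta=\bu^{t+1}-\bu^t\in\{-1,0,1\}^m$. The point $\balpha^t$ is uniform and independent of $(\bell,\beps)$. The event that some coordinate of $\bu^t$ lies in $\{0,R-1\}$ has probability at most $2m/R$. Since the increment of $\bar f$ always has norm at most $B$, this event contributes at most $2mB/R\le1$ to the expectation.

Now condition on $\bell$ and on a value of $\balpha^t$ outside this event. This fixes $b=\bu^t$, and with it the vectors $y_\omega$ of Corollary~\ref{cor:local}, while $\beps$ remains uniform. We have $\bdelta_i=\sigma(\balpha^t_i)\beps_i$ if $\bell_i>t$, and $\bdelta_i=0$ otherwise. Thus $\bdelta$ is a uniform sign vector in which a fixed set of coordinates has been replaced by their mean, zero. By Jensen's inequality and Definition~\ref{def:gamma},
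\[
\Ex\Big\|\sum_\omega\langle a_\omega,\bdelta\rangle y_\omega\Big\|\le\Ex\Big\|\sum_\omega\langle a_\omega,\beps\rangle y_\omega\Big\|\le\Gamma_A(Y).
\]
By Corollary~\ref{cor:local}, the conditional expectation of $\|\bar f(\bu^{t+1})-\bar f(\bu^t)\|$ is at most $\Gamma_A(Y)+1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
Lemma~\ref{lem:easy} gives the size bound and (\ref{eq:far}). By (\ref{eq:J}), we have $\|\bar f(b)-f(J(b))\|\le BL_0\le R/2$ for all $b\in Q(R)$. So (\ref{eq:near}) follows from Lemma~\ref{lem:walk} and the triangle inequality.
\end{proof}

\section{Subsets of \texorpdfstring{$L_p$}{Lp} in \texorpdfstring{$L_q$}{Lq}}\label{sec:lp}

We now apply Theorem~\ref{thm:disc} to the standard basis $(e_\omega)$ of $\ell_p^N$.

\begin{theorem}[Small Witnesses for $\ell_p^N$]\label{thm:witness}
Let $1\le p<q\le2$, and let $N=2^h$ with $h\ge1$. There is a set $X\subset\ell_p^N$ with $\log|X|\lesssim_q N^{2/q'}h^3$ and
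\[
\frac1{42}\cdot N^{1/p-1/q}\le c_q(X)\le N^{1/p-1/q}.
\]
Moreover, there is a probability measure $\mu$ on $X$, not a point mass, such that every $1$-Lipschitz map $f\colon X\to L_q$ and independent $\bx,\bx'\sim\mu$ satisfy
\begin{equation}\label{eq:avg}
\Ex\|f(\bx)-f(\bx')\|_q\le\frac{42}{N^{1/p-1/q}}\cdot\Ex\|\bx-\bx'\|_p .
\end{equation}
\end{theorem}

The upper bound on $c_q(X)$ is given by the identity map from $\ell_p^N$ to $\ell_q^N$. For the lower bound, we establish the two estimates in (\ref{eq:plan}).

\subsection{Easy Direction: The Averages Are Large in \texorpdfstring{$\ell_p^N$}{lp}}

\begin{lemma}\label{lem:large}
Every $N\times m$ sign matrix $A$ satisfies $\Ex\|\sum_\omega\langle a_\omega,\beps\rangle e_\omega\|_p\ge\sqrt{m/3}\cdot N^{1/p}$.
\end{lemma}

\begin{proof}
The variable $\langle a_\omega,\beps\rangle$ has second moment $m$ and fourth moment at most $3m^2$. By H\"older's inequality, $\Ex|\langle a_\omega,\beps\rangle|\ge m^{3/2}/\sqrt{3m^2}=\sqrt{m/3}$. The lemma follows because $\|x\|_p\ge N^{1/p-1}\|x\|_1$ on $\R^N$.
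\end{proof}

\subsection{Hard Direction: The Averages Are Small in \texorpdfstring{$L_q$}{Lq}}

The next estimate is standard (see \cite{BDGJN77}); we include the proof to keep track of constants.

\begin{lemma}\label{lem:matrix}
Let $1<q\le2$ and $m\ge q'N^{2/q'}$. There is an $N\times m$ sign matrix $A$ such that
\[
\Big\|\sum_\omega t_\omega a_\omega\Big\|_2\le3\sqrt m\cdot\|t\|_q\qquad\text{for all }t\in\R^N.
\]
\end{lemma}

\begin{proof}
For an $N\times m$ matrix $M$, let $\|M\|$ be the supremum of $\langle Ms,t\rangle$ over $\|s\|_2\le1$ and $\|t\|_q\le1$. We need a sign matrix with $\|A\|\le3\sqrt m$. Since $q\le2$, the unit ball of $\ell_q^N$ lies in the Euclidean unit ball. By Theorem~\ref{thm:chevet}, a standard Gaussian matrix satisfies
\[
\Ex\|\bG\|\le\Ex\|\bg\|_2+\Ex\|\bg'\|_{q'}\le\sqrt m+\sqrt{q'}\,N^{1/q'}\le2\sqrt m .
\]
Here we used that a standard Gaussian has $L_r$-norm at most $\sqrt r$ for $r\ge2$. Let $\bA$ be the matrix of signs of $\bG$. Then $\Ex[\bG\mid\bA]=\sqrt{2/\pi}\cdot\bA$, so Jensen's inequality gives $\Ex\|\bA\|\le\sqrt{\pi/2}\cdot2\sqrt m\le3\sqrt m$.
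\end{proof}

\begin{lemma}\label{lem:small}
The matrix of Lemma~\ref{lem:matrix} satisfies $\Gamma_A(L_q)\le3\sqrt m\cdot N^{1/q}$.
\end{lemma}

\begin{proof}
Let $y_\omega\in L_q$ have norm at most $1$. Since $q\le2$, every $w\in\R^m$ satisfies $\Ex|\langle w,\beps\rangle|^q\le\|w\|_2^q$. By Fubini's theorem and Lemma~\ref{lem:matrix},
\begin{align*}
\Ex\Big\|\sum_\omega\langle a_\omega,\beps\rangle y_\omega\Big\|_q^q
&=\int\Ex\Big|\Big\langle\sum_\omega y_\omega(s)a_\omega,\beps\Big\rangle\Big|^q\,ds
\le\int\Big\|\sum_\omega y_\omega(s)a_\omega\Big\|_2^q\,ds\\
&\le(3\sqrt m)^q\int\sum_\omega|y_\omega(s)|^q\,ds\le(3\sqrt m)^q\cdot N.
\end{align*}
We take $q$-th roots and apply Jensen's inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:witness}]
Let $m=\lceil q'N^{2/q'}\rceil$, and let $A$ be given by Lemma~\ref{lem:matrix}. Apply Theorem~\ref{thm:disc} with $V=\ell_p^N$ and $z_\omega=e_\omega$. Since $m\le2q'N$, we have $\log(Nm)\lesssim_q h$, and so $\log|X|\lesssim_qN^{2/q'}h^3$. By Lemmas~\ref{lem:large} and~\ref{lem:small}, every $1$-Lipschitz $f\colon X\to L_q$ satisfies
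\[
\frac{\Ex\|f(\bx)-f(\bx')\|_q}{\Ex\|\bx-\bx'\|_p}
\le\frac{R\,(3\sqrt m\,N^{1/q}+3)}{(R/4)\sqrt{m/3}\,N^{1/p}}
\le\frac{24\sqrt3}{N^{1/p-1/q}} .
\]
As $24\sqrt3<42$, this proves (\ref{eq:avg}). For an embedding with distortion $D$, the ratio on the left is at least $1/D$. Hence $D\ge N^{1/p-1/q}/42$.
\end{proof}

\subsection{The Bound in Terms of the Number of Points}

\begin{corollary}\label{cor:both}
Let $1\le p<q\le2$, and let $n,N\ge2$ be integers. There is an $n$-point set $X\subset\ell_p^N$ with
\[
c_q(X)\gtrsim_q\min\left\{N^{1/p-1/q},\ \left(\frac{\log n}{\log^3N}\right)^{\theta(p,q)}\right\}.
\]
\end{corollary}

\begin{proof}
Let $C_q2^{2h/q'}h^3$ be the bound on $\log|X|$ in Theorem~\ref{thm:witness}. Choose the largest $h\ge1$ such that $2^h\le N$ and $C_q2^{2h/q'}h^3\le\log n$. If there is no such $h$, then $\log n\lesssim_q1$, and the claim holds because $c_q(X)\ge1$ and $\theta(p,q)\le1/2$.

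Otherwise, take the set of Theorem~\ref{thm:witness} in the first $2^h$ coordinates, and add arbitrary points until it has $n$ elements. Then
\[
c_q(X)\ge\frac1{42}\cdot2^{h(1/p-1/q)}=\frac1{42}\cdot\big(2^{2h/q'}\big)^{\theta(p,q)}.
\]
If $2^{h+1}>N$, this is at least $N^{1/p-1/q}/84$. If $2^{h+1}\le N$, the maximality of $h$ gives $2^{2h/q'}\gtrsim_q\log n/(h+1)^3\ge\log n/\log^3N$.
\end{proof}

For $p=1$, the identity map and Theorem~\ref{thm:cnr} give $c_q(X)\lesssim\min\{N^{1-1/q},\sqrt{\log n}\}$ for all $n$-point sets $X\subset\ell_1^N$. So in this case Corollary~\ref{cor:both} is tight for all $n$ and $N$, up to a factor $O_q(\log^{3/2}N)$. In particular, a subset of $\ell_1^N$ with $c_q(X)\gtrsim N^{1-1/q}$ must have $\log|X|\gtrsim N^{2/q'}$.

\begin{corollary}\label{cor:n}
Let $1\le p<q\le2$. For every $n\ge4$, there is an $n$-point set $X\subset L_p$ with
\[
c_q(X)\gtrsim_q\left(\frac{\log n}{(\log\log n)^3}\right)^{\theta(p,q)}.
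\]
\end{corollary}

\begin{proof}
Apply Corollary~\ref{cor:both} with $N=\lceil(\log n)^{q'/2}\rceil$. Then $N^{1/p-1/q}\ge(\log n)^{\theta(p,q)}$ and $\log N\lesssim_q\log\log n$. Finally, $\ell_p^N$ is isometric to a subspace of $L_p$.
\end{proof}

\appendix

\section{On the linear bound and the Euclidean endpoint}\label{sec:linear}

This appendix recalls how (\ref{eq:lewis}) follows from Lewis's theorem, and explains where our argument needs $q<2$. Neither part is used in the proofs above.

\paragraph{Subspaces.} Let $E$ be a $k$-dimensional subspace of $L_p$. Lewis's change of density \cite{Lew78} gives an isometric copy of $E$ in $L_p(\nu)$, for a probability measure $\nu$, with a basis $\phi_1,\dots,\phi_k$ which is orthonormal in $L_2(\nu)$ and satisfies $\sum_i\phi_i^2=k$ almost everywhere. For $x$ in this copy and $p\le2$, the Cauchy--Schwarz inequality gives
\[
\|x\|_\infty^2\le k\|x\|_2^2\le k\|x\|_\infty^{2-p}\|x\|_p^p,
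\]
so $\|x\|_\infty\le k^{1/p}\|x\|_p$. Therefore
\[
\|x\|_p\le\|x\|_q\le\|x\|_\infty^{1-p/q}\|x\|_p^{p/q}\le k^{1/p-1/q}\|x\|_p,
\]
which is (\ref{eq:lewis}).

\paragraph{The Euclidean Endpoint.} Our gain comes from Lemma~\ref{lem:matrix}, which allows $m$ to be much smaller than $N$. This is impossible when $q=2$. An $N\times m$ sign matrix has Frobenius norm $\sqrt{Nm}$ and rank at most $m$, so its largest singular value is at least $\sqrt N$. The conclusion of Lemma~\ref{lem:matrix} then forces $m\ge N/9$. Thus our construction has no bearing on the nonlinear Lewis problem for Hilbert space.

\end{document}
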